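\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Half a derivative on the force]{Half a derivative on the force: sharp well-posedness for Newton, Langevin and fractional Kramers dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

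\begin{abstract}
We determine how much regularity an external force $F(t,x)\in L^2_tH^\sigma_{x,\mathrm{loc}}$ needs for the kinetic Fokker--Planck equation with diffusion $(-\Delta_v)^s$, and for its trajectories, to be well posed. Bounded solutions of the equation are unique if $\sigma\ge0$ and $\sigma>\frac{1-2s}{2(1+2s)}$, which is half of the exponent suggested by scaling. Trajectories with bounded densities are pathwise unique if $\sigma>\frac12$, for every $s$ and also without noise. This lowers the exponent $\frac34$ of Champagnat and Jabin for Newton's equation and, for forces depending on time and position, the exponent $\frac23$ known for the Langevin equation. Counterexamples show that both thresholds are optimal. The main tool is a velocity averaging estimate along rough families of curves, proved by induction on scales.
\end{abstract}

\keywords{Fractional kinetic Fokker--Planck equation, kinetic transport equation, rough force fields, velocity averaging, pathwise uniqueness.}
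\subjclass[2020]{Primary: 35Q84, 60H10; Secondary: 35Q83, 34A12.}

\maketitle

\section{Introduction}

This paper concerns uniqueness for the fractional kinetic Fokker--Planck equation in an external force field,
\begin{equation}\label{eq:pde}
\begin{cases}
\partial_tf+v\cdot\nabla_xf+F(t,x)\cdot\nabla_vf=\operatorname{div}_v(\nabla\Psi(v)f)-(-\Delta_v)^sf&\text{in }(0,1)\times\R^{2d},\\
f(0,x,v)=f_0(x,v)&\text{in }\R^{2d}.
\end{cases}
\end{equation}
Here $s\in(0,1]$, the operator $(-\Delta_v)^s$ is the fractional Laplacian in the velocity variable, and $\Psi$ is a friction potential. We also allow $s=0$, by which we mean that the diffusion term is deleted. Then \eqref{eq:pde} is the kinetic transport equation. The unit time interval is only a normalisation.

Equation \eqref{eq:pde} governs the law of the solution $Z=(X,V)$ of the Langevin equation
\begin{equation}\label{eq:sde}
dX_t=V_t\,dt,\qquad dV_t=\big(F(t,X_t)-\nabla\Psi(V_t)\big)\,dt+dL_t,
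\end{equation}
where $L$ is the L\'evy process with generator $-(-\Delta)^s$. For $s=0$ we put $L=0$, and \eqref{eq:sde} is Newton's equation.

For $F=0$, Duong and Lu \cite{DuLu} constructed weak solutions of \eqref{eq:pde} by alternating fractional diffusion with an optimal transport step, extending \cite{BA}. They left uniqueness open and proposed the addition of an external force as a next problem. If the force is Lipschitz, uniqueness now follows from the superposition principle of \cite{RXZ}. The forces of kinetic theory, however, are usually generated by the particles themselves. They depend on time and can be far from Lipschitz; see for instance \cite{HRZ}. One therefore wants to know how rough $F$ may be.

Without noise, the theories of DiPerna and Lions \cite{DL}, Bouchut \cite{Bou} and Ambrosio \cite{Amb} ask for one derivative of $F$, in $L^1$ or as a measure. Champagnat and Jabin \cite{CJ} found that the second order structure allows less. They proved well-posedness of the flow for time-independent $F\in L^\infty\cap H^{3/4}$, and showed that their estimates need at least half a derivative. Time-independent forces in dimension one are special because of the conserved energy \cite{Hau}.

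With Brownian noise, pathwise uniqueness holds for drifts with $\frac23$ of a derivative in $x$, or slightly more \cite{CdR,WZ,FFPV}. For $\frac12<s<1$ the corresponding exponent is $\frac{1+s}{1+2s}$ \cite{HWZ}. These results also allow rough dependence on $v$. A different class of kinetic equations is treated in \cite{LMP}. Uniqueness in law is usually proved by treating the drift as a perturbation of the noise, as in \cite{MM} for $s>\frac12$. Under the scaling $(t,x,v)\mapsto(\rho^{2s}t,\rho^{1+2s}x,\rho v)$, a force in $L^\infty_tC^\sigma_x$ is of lower order only if $\sigma>\frac{1-2s}{1+2s}$.

Our aim is to find the true thresholds for forces $F(t,x)$. They turn out to be
\[
\sigma_s:=\frac{1-2s}{2(1+2s)}\quad\text{for \eqref{eq:pde}},\qquad\qquad\frac12\quad\text{for the trajectories of \eqref{eq:sde}}.
\]
The two coincide when $s=0$. Noise lowers the first and has no effect on the second.

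\subsection{Main results}

\begin{assumption}\label{ass}
The field $\nabla\Psi$ is Lipschitz and $f_0$ is a bounded probability density. The force $F$ is Borel, and $|F(t,x)|\le m(t)(1+|x|)$ with $m\in L^2(0,1)$. For some $\sigma\ge0$, we have $\chi F\in L^2(0,1;H^\sigma(\R^d))$ for every $\chi\in C_c^\infty(\R^d)$.
\end{assumption}

\begin{definition}\label{def:sol}
A \emph{bounded weak solution} of \eqref{eq:pde} is a weakly continuous curve $(f(t))_{t\in[0,1]}$ of uniformly bounded probability densities such that, for all $t$ and all $\varphi\in C_c^2(\R^{2d})$,
\[
\int\varphi f(t)=\int\varphi f_0+\int_0^t\!\!\int f\big(v\cdot\nabla_x\varphi+(F-\nabla\Psi)\cdot\nabla_v\varphi-(-\Delta_v)^s\varphi\big).
\]
A \emph{solution} of \eqref{eq:sde} is an adapted c\`adl\`ag process $Z$ satisfying \eqref{eq:sde} on a filtered probability space on which $L$ is adapted and has increments independent of the past. It is \emph{regular} if the laws of $Z_t$, $t\in[0,1]$, have uniformly bounded densities. It is \emph{strong} if it is adapted to the completed filtration generated by $Z_0$ and $L$.
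\end{definition}

\begin{theorem}\label{thm:pde}
Let $s\in[0,1]$ and let Assumption \ref{ass} hold with $\sigma>\sigma_s$. Then \eqref{eq:pde} has exactly one bounded weak solution. Regular solutions of \eqref{eq:sde} with initial law $f_0$ exist, and they all have the same law.
\end{theorem}

For $s>\frac12$ one may take $\sigma=0$, so the growth condition on $F$ is enough.

\begin{theorem}\label{thm:path}
Let $s\in[0,1]$ and let Assumption \ref{ass} hold with $\sigma>\frac12$.
\begin{enumerate}
\item Two regular solutions of \eqref{eq:sde} on the same filtered space, with the same $Z_0$ and the same $L$, coincide almost surely. Every regular solution is strong, and is the limit in probability of the solutions with mollified force.
\item If $s=1$ and $F\in L^\infty(0,1;C^\sigma_{\mathrm{loc}})$, then pathwise uniqueness holds among all solutions and from every starting point.
\end{enumerate}
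\end{theorem}

For $s=0$, these theorems give existence and uniqueness of the regular Lagrangian flow, in the sense of \cite{Amb}, of Newton's equation. The next result shows that neither exponent can be lowered.

\begin{theorem}\label{thm:sharp}
Let $d\ge1$ and $\Psi=0$.
\begin{enumerate}
\item If $0\le s<\frac12$ and $0<\sigma<\sigma_s$, there is $F\in L^2(0,1;C^\sigma(\R^d))$ for which \eqref{eq:pde} has two different bounded weak solutions with $f_0=\one_{[0,1]^{2d}}$.
\item If $0\le s\le1$ and $0<\sigma<\frac12$, there is $F\in C^\sigma([0,1]\times\R^d)$ for which \eqref{eq:sde} has two different regular solutions with the same $Z_0$ and the same $L$.
\item If $s=0$, $d\ge2$ and $0<\sigma<\frac12$, there are a time-independent $F\in C^\sigma(\R^d)$ and a bounded $f_0$ for which \eqref{eq:pde} has two different bounded weak solutions.
\end{enumerate}
\end{theorem}

As in \cite{CJ}, we use the cancellation that occurs when the force is integrated along a trajectory. Along straight lines this gains half a derivative, by the dual form of the velocity averaging lemma \cite{GLPS}. Under a bounded force, a trajectory stays within $1/\lambda$ of a line only for a time $\lambda^{-1/2}$. This reduces the gain to $\frac14$, as in \cite{DL2}, and explains the exponent $\frac34$.

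The new point is that the trajectories need not be straight. It is enough that their \emph{relative} motion be nearly rectilinear (Theorem \ref{thm:avg}). Conversely, the averaging gain makes the relative motion nearly rectilinear for a longer time. Iterating these two implications leads to the optimal exponents.

Several ideas come from elsewhere. The induction on scales is modelled on arguments in Fourier restriction theory, in particular \cite{Guth}. Fields averaged along a path go back to \cite{Dav,CG}. Proving uniqueness in law by steering an approximation at small entropy cost is the generalised coupling method of \cite{KS,BM}. Our first counterexample is an infinite chain of plasma echoes \cite{GOM,Bed}, and it is related to the examples of Depauw \cite{Dep} and Tsirelson \cite{Tsi}. The second uses a random field, as Hess-Childs and Rowan \cite{HR} do for first order equations.

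\subsection{Organization of the paper}
Section \ref{sec:avg} proves the averaging estimate. Section \ref{sec:apriori} applies it to regular solutions. Theorems \ref{thm:pde} and \ref{thm:path} are proved in Section \ref{sec:proofs}, and Theorem \ref{thm:sharp} in Section \ref{sec:sharp}. Section \ref{sec:ext} lists what remains open.

\subsection{Notation}
A \emph{path} on a compact interval $J$ is a pair $\gamma=(X,V)$, where $V$ is c\`adl\`ag and $X$ is a primitive of $V$. Given two paths, $\bar\gamma=(\bar X,\bar V)$ denotes their difference. For $\tau=2^{-k}$, $\D_\tau$ is the set of closed dyadic subintervals of $[0,1]$ of length $\tau$. The \emph{spectrum} of a function is the support of its Fourier transform in $x$. The $C^\sigma$ norm includes the supremum norm. We write $e_1$ for the first coordinate vector.

\section{Velocity averaging along rough families of curves}\label{sec:avg}

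\subsection{Averaged fields}
Let $G\in L^2(J\times\R^d)$ have spectrum in $\{|\xi|\le2\lambda\}$. For a continuous curve $X$ put
\[
S(G,X,J)=\sup_{t,t'\in J}\Big|\int_t^{t'}G(u,X_u)\,du\Big|,\qquad
S^*_\lambda(G,X,J)=\sup_{y\in\R^d}\frac{S(G,X+y,J)}{(1+\lambda|y|)^d}.
\]
Both quantities increase with $J$ and are subadditive when $J$ is subdivided. Let $\pi_\lambda(dy)=\lambda^d(1+\lambda|y|)^{-2d}dy$. Its mass is finite and does not depend on $\lambda$.

\begin{lemma}\label{lem:peetre}
The following hold with $C=C(d)$.
\begin{enumerate}
\item $S^*_\lambda(G,X,J)^2\le C\int S(G,X+y,J)^2\,\pi_\lambda(dy)$.
\item If $e:J\to\R^d$ is Lipschitz and $\sup_J|e|+\int_J|\dot e|\le D$, then for $t,t'\in J$,
\[
\Big|\int_t^{t'}\big(G(u,X_u+e_u)-G(u,X_u)\big)du\Big|\le C\lambda D(1+\lambda D)^dS^*_\lambda(G,X,J).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
A function $g\in L^2(\R^d)$ with spectrum in $\{|\xi|\le2\lambda\}$ satisfies $g=g*\lambda^dk(\lambda\,\cdot)$ for a fixed Schwartz function $k$. Since $1+\lambda|y'|\le(1+\lambda|y|)(1+\lambda|y-y'|)$, this gives Peetre's inequalities
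\begin{equation}\label{eq:peetre}
\sup_y\frac{|g(y)|^2}{(1+\lambda|y|)^{2d}}\le C\int|g|^2d\pi_\lambda,\qquad
\sup_y\frac{|\nabla g(y)|}{(1+\lambda|y|)^d}\le C\lambda\sup_y\frac{|g(y)|}{(1+\lambda|y|)^d}.
\end{equation}
Apply them to $\Gamma_{t,t'}(y)=\int_t^{t'}G(u,X_u+y)\,du$. The first gives (1). The second gives (2), because differentiating $u\mapsto\Gamma_{t,u}(e_u)$ shows that the integral in (2) equals
\[
\Gamma_{t,t'}(e_{t'})-\Gamma_{t,t'}(0)-\int_t^{t'}\nabla\Gamma_{t,u}(e_u)\,\dot e_u\,du.\qedhere
\]
\end{proof}

We also use the Rademacher--Menshov inequality. Let $N=2^k$, and suppose that $\|\sum_{j\in A}I_j\|_{L^2}^2\le\sum_{j\in A}b_j$ for every block $A$ of consecutive indices in $\{1,\dots,N\}$. Then
\begin{equation}\label{eq:RM}
\Big\|\max_{l\le N}\Big|\sum_{j\le l}I_j\Big|\Big\|_{L^2}^2\le(k+1)^2\sum_{j\le N}b_j.
\end{equation}
This holds because $\{1,\dots,l\}$ is a union of at most one dyadic block of each length.

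\subsection{The averaging estimate}

\begin{definition}\label{def:adm}
Fix $\lambda,\delta,M>0$. Let $J=[t_0,t_0+\tau]$ and $r=1/(\lambda\tau)$. A measure $P$ on paths over $J$ is \emph{admissible} if:
\begin{enumerate}
\item[(a)] its image under $\gamma\mapsto\gamma_{t_0}$ is at most Lebesgue measure;
\item[(b)] it is concentrated on a set $\mathcal A$ such that the difference of any two paths of $\mathcal A$ satisfies $|\bar V|\le M+r$ on $J$ and
\begin{equation}\label{eq:rect}
|\bar V_{t'}-\bar V_t|\le\delta\Big(\frac{|\bar X_t|}\tau+|\bar V_t|+r\Big)\qquad\text{for all }t,t'\in J.
\end{equation}
\end{enumerate}
\end{definition}

The paths need not solve any equation, and several of them may start from the same point.

\begin{theorem}\label{thm:avg}
For every $\eps>0$ there is $\delta=\delta(d,\eps)>0$ with the following property. If $\lambda\tau\ge1$, $P$ is admissible, and $G\in L^2(J\times\R^d)$ has spectrum in $\{\lambda/2\le|\xi|\le2\lambda\}$, then
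\[
\int S^*_\lambda(G,X,J)^2\,dP\le C(d,\eps,M)\,\frac{(\lambda\tau)^\eps}\lambda\,\|G\|^2_{L^2(J\times\R^d)}.
\]
\end{theorem}

\begin{proof}
Let $N\ge2$ be a power of $2$, to be chosen, and put $\delta=1/N$. For fixed $\lambda$ and $M$, let $K(\tau)$ be the best constant in
\[
\int S(G,X,J)^2dP\le K(\tau)\|G\|^2_{L^2(J\times\R^d)}
\]
over all intervals of length $\tau$ and all $P$ and $G$ as in the statement. Translating $G$ in $x$ changes neither its spectrum nor its norm. By Lemma \ref{lem:peetre}(1), it is therefore enough to bound $K(\tau)$. We shall prove that
\begin{align}
K(\tau)&\le C(d,M,N)\,\lambda^{-1}&&\text{if }1\le\lambda\tau\le N,\label{eq:base}\\
K(\tau)&\le C_d(\log N)^2K(\tau/N)&&\text{if }\lambda\tau>N,\label{eq:step}
\end{align}
where $C_d$ depends only on $d$. The theorem follows on choosing $N$ with $C_d(\log N)^2\le N^\eps$ and iterating. We may assume $t_0=0$.

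\emph{Step 1: proof of \eqref{eq:base}.} Here $r\le1$. Fix $\gamma^*\in\mathcal A$. For every $\gamma\in\mathcal A$, the point $X_u$ lies within $(M+1)N/\lambda$ of $X_0+X^*_u-X^*_0$. Hence by \eqref{eq:peetre},
\[
|G(u,X_u)|^2\le C(d,M,N)\int|G(u,X_0+X_u^*-X_0^*+y)|^2\,\pi_\lambda(dy).
\]
Under $P$ the variable $X_0$ has density at most $C(M+1)^d$, by (a) and (b). The Cauchy--Schwarz inequality in time now gives $K(\tau)\le C(d,M,N)\tau$, and $\tau\le N/\lambda$.

\emph{Step 2: comparison with affine families.} From now on $\lambda\tau>N$, and constants depend only on $d$. Write $\|(x,v)\|=|x|/\tau+|v|$, and put
\[
n=\frac N{12\sqrt d},\qquad Q=\Big[-\frac n\lambda,\frac n\lambda\Big)^d\times[-nr,nr)^d.
\]
For $h=(h_x,h_v)$ let $\ell^h$ be the path $\ell^h_t=(h_x+th_v,h_v)$. Since $1/\lambda=r\tau$,
\begin{equation}\label{eq:ell}
\|\ell_t^h\|\le Nr/2\qquad\text{for }h\in2Q,\ t\in J.
\end{equation}
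By \eqref{eq:rect} and $\delta=1/N$, two paths of $\mathcal A$ satisfy
\begin{equation}\label{eq:close}
\|\bar\gamma_t\|\le Nr/2\quad\Longrightarrow\quad\sup_{t'\in J}|\bar V_{t'}-\bar V_t|\le r.
\end{equation}

Tile $\R^{2d}$ by translates of $Q$. For each tile $B$ in which some path of $\mathcal A$ starts, choose one such path $\gamma^B$. Let $X^{B,h}$ be the position component of $\gamma^B+\ell^h$. Suppose that $\gamma\in\mathcal A$ starts in $B$, and put $h=\gamma_0-\gamma_0^B\in2Q$. By \eqref{eq:ell} and \eqref{eq:close}, the curve $e=X-X^{B,h}$ satisfies $e_0=0$ and $|\dot e|\le r$. Lemma \ref{lem:peetre}(2) with $D=2/\lambda$ gives
\[
S(G,X,J)\le CS_\lambda^*(G,X^{B,h},J).
\]
Using (a), and then Lemma \ref{lem:peetre}(1), we get
\begin{equation}\label{eq:affine}
\int S(G,X,J)^2dP\le C\sup_y\sum_B\int_{2Q}S(G_y,X^{B,h},J)^2\,dh,\qquad G_y=G(\cdot,\cdot+y).
\end{equation}

\emph{Step 3: orthogonality.} Fix $y$ and $B$. Divide $J$ into intervals $J_1,\dots,J_N$ of length $\tau/N$, and put
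\[
I_j(h)=\int_{J_j}G_y(u,X_u^B+h_x+uh_v)\,du.
\]
As a function of $h\in\R^{2d}$, $I_j$ is a superposition of plane waves with frequencies $(\xi,u\xi)$, where $u\in J_j$ and $\lambda/2\le|\xi|\le2\lambda$. Choose a Schwartz function $w_0\ge0$, with $w_0\ge1$ on $[-2,2]^{2d}$, whose Fourier transform is supported in the unit ball. Let $w(h)=w_0(\lambda h_x/n,\lambda\tau h_v/n)$, so that $w\ge1$ on $2Q$.

If $\int I_j\cdot I_k\,w\,dh\ne0$, there are $u\in J_j$, $u'\in J_k$ and $\xi,\xi'$ in the annulus such that
\[
|\xi-\xi'|\le\lambda/n,\qquad|u\xi-u'\xi'|\le\lambda\tau/n.
\]
Then $|u-u'|\,|\xi|\le2\lambda\tau/n$, so $|u-u'|\le4\tau/n$ and $|j-k|\le48\sqrt d+1$. Hence \eqref{eq:RM} applies in $L^2(w\,dh)$ with $b_j=C\int|I_j|^2w$. Moreover,
\[
S(G_y,X^{B,h},J)\le2\max_l\Big|\sum_{j\le l}I_j(h)\Big|+2\max_jS(G_y,X^{B,h},J_j).
\]
We conclude that
\begin{equation}\label{eq:orth}
\int_{2Q}S(G_y,X^{B,h},J)^2dh\le C(\log N)^2\sum_{j=1}^N\sum_{Q'}w_{Q'}\int_{Q'}S(G_y,X^{B,h},J_j)^2dh.
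\end{equation}
Here $Q'$ runs over all tiles, $w_{Q'}=\sup_{Q'}w$, and $\sum_{Q'}w_{Q'}\le C$.

\emph{Step 4: the affine families are admissible at the next scale.} Fix $j$ and $Q'$. Let $P'$ be the sum over $B$ of the images of $\one_{Q'}dh$ under $h\mapsto(\gamma^B+\ell^h)|_{J_j}$. We claim that $P'/C$ is admissible on $J_j$, where $\tau$ and $r$ become $\tau/N$ and $Nr$.

The difference of two of these paths is $\tilde\gamma=\bar\gamma+\ell^h$, where $\bar\gamma=\gamma^B-\gamma^{B'}$ and $h\in2Q$. By \eqref{eq:rect} and \eqref{eq:ell},
\[
|\tilde V_{t'}-\tilde V_t|=|\bar V_{t'}-\bar V_t|\le\delta\Big(\|\tilde\gamma_t\|+\frac{Nr}2+r\Big)\le\delta\Big(\frac{|\tilde X_t|}{\tau/N}+|\tilde V_t|+Nr\Big).
\]
Similarly $|\tilde V|\le M+Nr$. This proves (b).

For each $t$, the map $h\mapsto\gamma_t^B+\ell^h_t$ is a volume-preserving bijection. So the density of $P'$ at time $t$ and at a point $z$ is the number of tiles $B$ for which $z=\gamma_t^B+\ell_t^h$ with $h\in Q'$. If $B$ and $B'$ are two such tiles, then $\|\gamma_t^B-\gamma_t^{B'}\|\le Nr/2$ by \eqref{eq:ell}. Then \eqref{eq:close} gives $\|\gamma_0^B-\gamma_0^{B'}\|\le2Nr=24\sqrt d\,nr$. The number of such tiles is therefore at most $C$, which proves (a).

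The claim gives
\[
\sum_B\int_{Q'}S(G_y,X^{B,h},J_j)^2dh\le CK(\tau/N)\|G\|^2_{L^2(J_j\times\R^d)}.
\]
Together with \eqref{eq:affine} and \eqref{eq:orth}, this proves \eqref{eq:step}.
\end{proof}

\section{A priori estimates for regular solutions}\label{sec:apriori}

Let Assumption \ref{ass} hold. Fix $R\ge1$ and $\chi\in C_c^\infty(\R^d)$ with $\chi=1$ on $\{|x|\le R\}$. In this section and the next, $\lambda$ and $\nu$ run over $1,2,4,\dots$. Take a Littlewood--Paley decomposition $\chi F=\sum_\nu F_\nu$. Thus $F_1$ has spectrum in $\{|\xi|\le2\}$, each other $F_\nu$ has spectrum in $\{\nu/2\le|\xi|\le2\nu\}$, and
\[
\|F_\nu\|_{L^2((0,1)\times\R^d)}\le C\nu^{-\sigma}.
\]
For a path on $J$, define
\[
a_\nu(J)=S^*_\nu(F_\nu,X,J),\qquad E_\lambda(J)=|J|\sum_\nu\min(\nu,\lambda)\,a_\nu(J).
\]
The value $\lambda=\infty$ is allowed in $E_\lambda$.

A path on $J=[t_0,t_0+\tau]$ will be called an \emph{$R$-trajectory driven by $\omega$} if $|\gamma|\le R$ on $J$, if
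\[
V_t=V_{t_0}+\int_{t_0}^t\big(F(u,X_u)-\nabla\Psi(V_u)\big)du+\omega_t,
\]
and if the series $\sum_\nu F_\nu(u,X_u)$ converges to $F(u,X_u)$ in $L^1(J)$.

\begin{lemma}\label{lem:rect}
For every $\delta>0$ there is $\delta'>0$ with the following property. Let $\lambda\le\infty$ and $\tau=|J|\le\delta'$. If two $R$-trajectories on $J$ are driven by the same $\omega$, and both satisfy $E_\lambda(J)\le\delta'$, then \eqref{eq:rect} holds with $r=1/(\lambda\tau)$.
\end{lemma}

\begin{proof}
Let $D=\sup_J(|\bar X|+\tau|\bar V|)+1/\lambda$, which we may assume to be positive. Write $a_\nu$ and $a_\nu'$ for the values of $a_\nu(J)$ on the two trajectories. For all $\nu$ and all $t,t'\in J$,
\[
\Big|\int_t^{t'}\big(F_\nu(u,X_u)-F_\nu(u,X'_u)\big)du\Big|\le CD\min(\nu,\lambda)(a_\nu+a'_\nu).
\]
If $\nu D\le1$, then $\nu\le\lambda$ and this is Lemma \ref{lem:peetre}(2). If $\nu D>1$, then $D\min(\nu,\lambda)\ge1$ and we bound the two integrals separately.

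The noise cancels in $\bar V$, and friction contributes at most $CD$. So $O=\sup_{t,t'}|\bar V_{t'}-\bar V_t|$ satisfies $O\le C\delta'D/\tau$. On the other hand, for every $t\in J$,
\[
D/\tau\le|\bar X_t|/\tau+2|\bar V_t|+2O+r.
\]
For small $\delta'$ the term $2O$ can be absorbed, and \eqref{eq:rect} follows.
\end{proof}

Now let $Z$ be a regular solution, with densities bounded by $A$. Let $\Omega_R$ be the event that $Z$ is an $R$-trajectory on $[0,1]$ driven by $L$. The partial sums of $\sum_\nu F_\nu$ converge to $\chi F$ almost everywhere and are bounded by $Cm(t)$, and each $X_t$ has a density. Hence $\Omega_R$ differs from $\{\sup_t|Z_t|\le R\}$ by a null set. Below, $a_\nu$ and $E_\lambda$ are evaluated along $Z$, and $\tau$ runs over $1,\frac12,\frac14,\dots$.

\begin{proposition}\label{prop:main}
Let $\theta_*=\max(\frac12-\sigma,0)$ and $\theta_*<\theta\le\frac34$. Almost surely on $\Omega_R$,
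\begin{gather}
\sup_{\nu,\tau}\ \frac{\nu^{1+2\sigma-\eps}}{1+\tau\nu^\theta}\sum_{J\in\D_\tau}a_\nu(J)^2<\infty\qquad\text{for every }\eps>0,\tag{A$_\theta$}\\
\lim_{\lambda\to\infty}\ \sup_{\tau\le\lambda^{-\theta}}\ \sum_{J\in\D_\tau}E_\lambda(J)^2=0.\tag{B$_\theta$}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1: $(\mathrm B_\theta)$ implies $(\mathrm A_\theta)$.} Fix $\eps>0$. Take $\delta$ from Theorem \ref{thm:avg} and $\delta'$ from Lemma \ref{lem:rect}. For $\lambda_0\ge2$ with $\lambda_0^{-\theta}\le\delta'$, let $\Omega'\subset\Omega_R$ be the event that $E_\lambda(J)\le\delta'$ for all $\lambda\ge\lambda_0$ and all dyadic $J$ with $|J|\le\lambda^{-\theta}$. By $(\mathrm B_\theta)$, these events exhaust $\Omega_R$ up to a null set as $\lambda_0\to\infty$. We claim that for such $\lambda$ and $J$,
\begin{equation}\label{eq:moment}
\E\big[\one_{\Omega'}a_\lambda(J)^2\big]\le C\min(|J|,\lambda^{-1+\eps})\,\|F_\lambda\|^2_{L^2(J\times\R^d)}.
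\end{equation}

The bound with the factor $|J|$ follows from Lemma \ref{lem:peetre}(1) and the Cauchy--Schwarz inequality, because on $\Omega_R$ each $X_u$ has density at most $CAR^d$. So assume $|J|\ge1/\lambda$. Let $t_0=\min J$, and condition on $\omega=(L_t-L_{t_0})_{t\in J}$. Let $P_\omega$ be the conditional law of $Z|_J$, restricted to the set of $R$-trajectories driven by $\omega$ that satisfy $E_\lambda(J)\le\delta'$. Since $Z_{t_0}$ is independent of $\omega$, the measure $P_\omega/A$ satisfies condition (a) of Definition \ref{def:adm} for almost every $\omega$. It satisfies (b) with $M=2R$ by Lemma \ref{lem:rect}. Theorem \ref{thm:avg}, integrated in $\omega$, gives \eqref{eq:moment}.

Summing \eqref{eq:moment}, we obtain
\[
\E\Big[\one_{\Omega'}\sum_{\lambda\ge\lambda_0}\lambda^{1+2\sigma-2\eps}\sum_{\tau\le\lambda^{-\theta}}\sum_{J\in\D_\tau}a_\lambda(J)^2\Big]\le C\sum_\lambda\lambda^{-\eps}\log\lambda<\infty.
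\]
On $\Omega'$ this proves $(\mathrm A_\theta)$, with $2\eps$ in place of $\eps$, in the range $\nu\ge\lambda_0$, $\tau\le\nu^{-\theta}$. If $\tau>\nu^{-\theta}$, subdivide each $J\in\D_\tau$ into intervals of the largest dyadic length not exceeding $\nu^{-\theta}$. There are at most $2\tau\nu^\theta$ of them, and we use subadditivity and the Cauchy--Schwarz inequality. For $\nu<\lambda_0$ it is enough that $a_\nu(J)\le C\int_Jm$.

\emph{Step 2: $(\mathrm A_{3/4})$ holds.} Since $m\in L^2$, two $R$-trajectories driven by the same $\omega$ satisfy $|\bar V_{t'}-\bar V_t|\le C\tau^{1/2}$ on an interval of length $\tau$. If $\tau\le\lambda^{-3/4}$, this is at most $C\lambda^{-1/8}r$. So \eqref{eq:rect} holds for all large $\lambda$, with no condition on $E_\lambda$. The argument of Step 1 then applies with $\Omega'=\Omega_R$.

\emph{Step 3: if $\theta\le\theta'\le\frac34$ and $\theta'-\theta\le\theta-\theta_*$, then $(\mathrm A_{\theta'})$ implies $(\mathrm B_\theta)$.} For $\tau\le\lambda^{-\theta}$ we have
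\[
1+\tau\nu^{\theta'}\le2\lambda^{\theta'-\theta}\max(1,\nu/\lambda)^{3/4}.
\]
Let $0<\eps<\frac18$. By Minkowski's inequality, with a random constant $C$,
\begin{align*}
\Big(\sum_{J\in\D_\tau}E_\lambda(J)^2\Big)^{1/2}
&\le C\lambda^{-\theta+\frac{\theta'-\theta}2}\Big(\sum_{\nu\le\lambda}\nu^{\frac12-\sigma+\eps}+\lambda\sum_{\nu>\lambda}\nu^{-\frac12-\sigma+\eps}(\nu/\lambda)^{\frac38}\Big)\\
&\le C\lambda^{-\theta+\frac{\theta'-\theta}2+\theta_*+\eps}\le C\lambda^{-\frac{\theta-\theta_*}2+\eps}.
\end{align*}
This tends to zero if $\eps$ is small.

Starting from Step 2 and alternating Steps 3 and 1, we reach any $\theta>\theta_*$ in finitely many steps.
\end{proof}

\section{Proofs of Theorems \ref{thm:pde} and \ref{thm:path}}\label{sec:proofs}

\subsection{Approximation and superposition}
We first record two standard facts in the form in which we need them.

\begin{lemma}\label{lem:compact}
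Let $F^n\to F$ in $L^1_{\mathrm{loc}}([0,1]\times\R^d)$, where $|F^n|\le Cm(t)(1+|x|)$ and each $F^n$ is locally Lipschitz in $x$ with time-integrable constants. Let $Z_0^n\to Z_0$ almost surely, where the $Z^n_0$ are jointly independent of $L$ and have densities at most $A$. Let $Z^n$ solve \eqref{eq:sde} with force $F^n$ and datum $Z_0^n$.

Then the laws of $(Z^n-(0,L),L)$ are tight, with the uniform topology on the first component. Every limit point gives a regular solution with force $F$ and with densities at most $Ae^{\|\Delta\Psi\|_\infty}$. For two such sequences with the same $Z_0$ and $L$, every joint limit point gives two regular solutions on one filtered space, with the same datum and the same noise.
\end{lemma}

\begin{proof}
For a fixed path of $L$, the flow is a locally bi-Lipschitz bijection with Jacobian at least $e^{-\|\Delta\Psi\|_\infty}$. This gives the density bound for $Z^n$. By Gronwall's lemma, $\sup|Z^n|\le C(1+|Z_0^n|+\sup|L|)$. The equation then bounds $Z^n-(0,L)$ in $C^{1/2}$ by a similar quantity, which gives tightness.

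The density bound passes to the limit. So does the independence of the increments of $L$ from the joint past. To pass to the limit in $\int_0^tF^n(u,X_u^n)\,du$, replace $F^n$ and $F$ by a continuous field $\tilde F$. On $\{\sup|Z^n|\le R\}$ the expected error is at most $CR^d\|F^n-\tilde F\|_{L^1((0,1)\times B_R)}$, by the density bound, and the same estimate holds for the limit process. Now let $n\to\infty$, then $\tilde F\to F$, then $R\to\infty$.
\end{proof}

Taking for $F^n$ the mollifications of $F$ in $x$, we obtain a regular solution with initial law $f_0$. By It\^o's formula, the marginals of a regular solution form a bounded weak solution of \eqref{eq:pde}. The converse also holds.

\begin{lemma}\label{lem:super}
Every bounded weak solution of \eqref{eq:pde} is the curve of marginals of a regular solution of \eqref{eq:sde}.
\end{lemma}

\begin{proof}
We use the following case of the superposition principle \cite[Theorem 1.5]{RXZ}. Consider a time-dependent generator whose drift is Borel and of linear growth uniformly in time, and whose diffusion and jump part is a bounded multiple of $-(-\Delta_v)^s$. Then every weakly continuous probability solution of the forward equation is the curve of marginals of a solution of the martingale problem.

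The deterministic time change $t\mapsto\int_0^t(1+m)$ puts \eqref{eq:pde} in this form. Changing time back gives a solution $Z$ of the martingale problem for \eqref{eq:sde}. By \cite[Theorems II.2.42 and II.4.15]{JS}, $X$ is a primitive of $V$, and $V_t-V_0-\int_0^t(F-\nabla\Psi)\,du$ is a L\'evy process for the filtration of $Z$, with the law of $L$.
\end{proof}

\subsection{Pathwise uniqueness}

\begin{proof}[Proof of Theorem \ref{thm:path}]
Suppose that two $R$-trajectories on $[0,1]$ have the same starting point and the same noise, and that both satisfy
\begin{equation}\label{eq:sum}
\sum_\nu\nu\,a_\nu([0,1])<\infty.
\end{equation}
Then $E_\infty(J)\le C|J|$ for both. So Lemma \ref{lem:rect} applies with $\lambda=\infty$ and $r=0$ on all sufficiently short intervals. By \eqref{eq:rect}, if $\bar\gamma$ vanishes at the left end of such an interval, it vanishes on all of it. Hence the two trajectories coincide. Since $R$ is arbitrary, it remains to prove \eqref{eq:sum} almost surely on $\Omega_R$.

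(1) Here $\theta_*=0$. By $(\mathrm A_\theta)$ with $\tau=1$,
\[
a_\nu([0,1])\le C\nu^{-\frac12-\sigma+\frac{\theta+\eps}2}.
\]
This gives \eqref{eq:sum} when $\theta+\eps<2\sigma-1$, and proves pathwise uniqueness.

Now let $Z$ be a regular solution. Let $Z^n$ be the solutions with mollified forces and with the same $Z_0$ and $L$. By Lemma \ref{lem:compact} and pathwise uniqueness, every joint limit in law of two subsequences of $(Z^n)$ is carried by the diagonal. By \cite[Lemma 1.1]{GK}, $Z^n$ converges uniformly in probability. The limit is a strong regular solution, so it equals $Z$.

(2) Let $Z$ start from $(x,v)$. As $\chi F$ is H\"older continuous in $x$, the series $\sum_\nu F_\nu$ converges uniformly, and $\|F_\nu\|_\infty\le C\nu^{-\sigma}$. So $Z$ is an $R$-trajectory whenever $\sup|Z|\le R$. The drift of $V$ is almost surely square integrable in time. Hence the law of $V-v$ is absolutely continuous with respect to that of $L$ \cite[Theorem 7.4]{LS}. It is therefore enough to prove \eqref{eq:sum} for $X_u=x+uv+\int_0^uL$.

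Given $X_u$, the velocity $v+L_u$ is Gaussian with covariance $\frac u2I$. So for $u'>u$, the conditional law of $X_{u'}$ given $X_u$ is an isotropic Gaussian of variance at least $\frac u2(u'-u)^2$. For $\nu\ge2$ we have $\|e^{t\Delta}F_\nu\|_\infty\le Ce^{-ct\nu^2}\|F_\nu\|_\infty$. Therefore, uniformly in $y$,
\begin{align*}
\E\Big|\int_t^{t'}F_\nu(u,X_u+y)\,du\Big|^2&\le C\nu^{-2\sigma}\int_t^{t'}\!\!\int_u^\infty e^{-c\nu^2u(u'-u)^2}du'\,du\\
&\le C\nu^{-1-2\sigma}\int_t^{t'}\frac{du}{\sqrt u}.
\end{align*}
Apply \eqref{eq:RM} to the integrals over the intervals of $\D_{1/\nu}$. An integral over part of such an interval is at most $C\nu^{-1-\sigma}$. With Lemma \ref{lem:peetre}(1) we obtain
\[
\E\,a_\nu([0,1])^2\le C\nu^{-1-2\sigma}(\log\nu)^2,
\]
and \eqref{eq:sum} follows because $\sigma>\frac12$.
\end{proof}

\subsection{Uniqueness in law}

\begin{proof}[Proof of Theorem \ref{thm:pde}]
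Existence was shown above. By Lemma \ref{lem:super}, it is enough to prove that the law of a regular solution $Z$ is determined by $f_0$. For $s=0$ this follows from Theorem \ref{thm:path}(1). Let $s>0$. The hypotheses $\sigma\ge0$ and $\sigma>\sigma_s$ allow us to fix $\theta$ with
\[
\theta_*<\theta<\frac{2s}{1+2s}.
\]
Fix $R$. For large $\lambda$, let $\tau$ be the largest dyadic length not exceeding $\lambda^{-\theta}$. Put $r=1/(\lambda\tau)$, $t_i=i\tau$ and $J_i=[t_i,t_{i+1}]$. Note that $r\to0$ as $\lambda\to\infty$.

Let $Y^\lambda$ solve \eqref{eq:sde} with datum $Z_0$ and with the force $H=\sum_{\nu\le\lambda}F_\nu$, which is Lipschitz in $x$ with a time-integrable constant. The law of $Y^\lambda$ does not depend on which solution $Z$ we started from. We shall modify its noise slightly so that it follows $Z$.

\emph{Step 1: a part of the noise that can be shifted.} On $[0,\tau]$, the process $L$ has the law of $W_t+\zeta\phi_t$, where $\phi$ takes values in $[0,1]$ and:
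\begin{enumerate}
\item[(i)] $\zeta\in\R^d$ is independent of the pair of processes $(W,\phi)$;
\item[(ii)] for $c\in\R^d$, the relative entropy of the law of $\zeta+c$ with respect to the law of $\zeta$ is at most $C|c|^2/r^2$;
\item[(iii)] $\phi=1$ on $[\tau/16,\tau]$, except with probability $o(\tau)$.
\end{enumerate}
For $s=1$, take $\zeta=L_{\tau/16}$ and $\phi_t=\min(1,16t/\tau)$. Then (ii) holds because $\theta<\frac23$ gives $r^2\le C\tau$.

For $s<1$, let $q$ be the probability density proportional to $(1+|h|^2)^{-(d+2s)/2}$. The L\'evy measure of $L$ dominates $c_0r^{-2s}r^{-d}q(h/r)\,dh$ for some $c_0>0$. So $L$ is the sum of a compound Poisson process with this L\'evy measure and an independent process. Let $T$ and $\zeta$ be the time and the size of the first jump of the compound Poisson process, and put $\phi_t=\one_{t\ge T}$. Property (i) is clear. Property (ii) follows from Taylor's formula, since $D^2\log q$ is bounded and $\int\nabla q=0$. Finally,
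\[
\Prob(T>\tau/16)=\exp(-c_0\tau r^{-2s}/16),
\]
and $\tau r^{-2s}$ is comparable to $\lambda^{2s-(1+2s)\theta}$, a positive power of $\lambda$. This gives (iii).

Enlarge the probability space by one independent uniform variable for each interval $J_i$. We can then write $L_{t_i+t}-L_{t_i}=W^i_t+\zeta_i\phi_t^i$ on $[0,\tau]$, where $(W^i,\phi^i,\zeta_i)$ has the above law and is a function of these increments and of the $i$-th uniform variable. Let $\mathcal G_i$ be generated by the past up to time $t_i$ and by the earlier uniform variables. The $i$-th triple is independent of $\mathcal G_i$ and is $\mathcal G_{i+1}$-measurable.

\emph{Step 2: the control and its cost.} Let $\tilde Y$ be defined like $Y^\lambda$, but with each $\zeta_i$ replaced by $\zeta_i+c_i$. Write $\tilde Y-Z=(\bar X,\bar V)$. Fix a small $\varrho>0$, and define recursively
\[
c_i=-\bar V_{t_i}-\bar X_{t_i}/\tau
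\]
as long as this keeps $\sum_{j\le i}|c_j|^2\le\varrho r^2$. From the first index at which it does not, put $c_i=0$. Each $c_i$ is $\mathcal G_i$-measurable.

By (i), (ii), the chain rule for relative entropy and its convexity, the law of $\big(Z_0,(W^i,\phi^i,\zeta_i+c_i)_i\big)$ has relative entropy at most $C\varrho$ with respect to the law of $\big(Z_0,(W^i,\phi^i,\zeta_i)_i\big)$. The processes $\tilde Y$ and $Y^\lambda$ are the same function of these two families. By Pinsker's inequality,
\begin{equation}\label{eq:TV}
\|\mathrm{Law}(\tilde Y)-\mathrm{Law}(Y^\lambda)\|_{TV}\le C\sqrt\varrho.
\end{equation}

\emph{Step 3: the controlled process follows $Z$.} Put $\eps_i=E_\lambda(J_i)+\tau$, evaluated along $Z$. Let $\Omega^\lambda\subset\Omega_R$ be the event that $\sum_i\eps_i^2\le\varrho^2$ and that every $\phi^i$ equals $1$ on $[\tau/16,\tau]$. By $(\mathrm B_\theta)$ and (iii), $\Prob(\Omega_R\setminus\Omega^\lambda)\to0$.

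Let $N_i=4|\bar X_{t_i}|/\tau+|\bar V_{t_i}|$, so that $N_0=0$ and $|c_i|\le N_i$. We prove by induction that on $\Omega^\lambda$,
\begin{equation}\label{eq:rec}
N_{i+1}\le\tfrac12N_i+C\eps_ir.
\end{equation}
Assume this for all indices below $i$. Then $\sum_{j\le i}N_j^2\le C\varrho^2r^2\le\varrho r^2$ if $\varrho$ is small. So the control has not been switched off, and $N_i\le r$. On $J_i$ we have $\bar V_t=\bar V_{t_i}+c_i\phi^i_{t-t_i}+\mathcal R_t$, where
\[
\mathcal R_t=\int_{t_i}^t\big(H(u,X_u+\bar X_u)-F(u,X_u)-\nabla\Psi(V_u+\bar V_u)+\nabla\Psi(V_u)\big)du.
\]
As long as $|\mathcal R|\le r$, we have $|\bar V|\le3r$ and $|\bar X|\le4/\lambda$. During that time, Lemma \ref{lem:peetre}(2) with $D=7/\lambda$ gives
\[
|\mathcal R_t|\le\frac C\lambda\sum_{\nu\le\lambda}\nu a_\nu(J_i)+\sum_{\nu>\lambda}a_\nu(J_i)+C\tau r\le C\eps_ir<r.
\]
Since $\mathcal R$ is continuous, this bound holds on all of $J_i$. By the choice of $c_i$,
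\[
\bar X_{t_{i+1}}=-c_i\int_0^\tau(1-\phi^i_t)\,dt+\int_{J_i}\mathcal R_t\,dt,\qquad
\bar V_{t_{i+1}}=-\frac{\bar X_{t_i}}\tau+\mathcal R_{t_{i+1}}.
\]
The integral of $1-\phi^i$ is at most $\tau/16$. Hence $N_{i+1}\le\frac14N_i+\frac14N_i+5\sup_{J_i}|\mathcal R|$, which is \eqref{eq:rec}. We have also shown that $\sup_t|\tilde Y_t-Z_t|\le7r$ on $\Omega^\lambda$.

\emph{Step 4: conclusion.} Let $\varphi$ be a bounded Lipschitz function of the values of a path at finitely many times. Combining \eqref{eq:TV} with Step 3, and then letting $\varrho\to0$, we get
\[
\limsup_{\lambda\to\infty}|\E\varphi(Z)-\E\varphi(Y^\lambda)|\le2\|\varphi\|_\infty\,\Prob\Big(\sup_t|Z_t|>R\Big).
\]
The same holds for any other regular solution $Z'$ with initial law $f_0$, with the same numbers $\E\varphi(Y^\lambda)$. Letting $R\to\infty$ gives $\E\varphi(Z)=\E\varphi(Z')$.
\end{proof}

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

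Throughout this section $\Psi=0$. In the proofs of parts (1) and (2) the force is parallel to $e_1$ and depends only on $(t,x_1)$. In the computations, $X$, $V$ and $L$ stand for first coordinates.

\subsection{A chain of echoes}
We build a force under which a phase of the form $\xi(t)X_t+\eta(t)V_t$ is almost conserved modulo $1$, while $\xi$ and $\eta$ tend to infinity as $t\to0$. The limit of the phase is then an extra initial datum that $f_0$ does not see.

\begin{proof}[Proof of Theorem \ref{thm:sharp}(1)]
Since $\sigma<\sigma_s$, we can choose $\kappa$ with
\begin{equation}\label{eq:kappa}
\kappa>\frac{1+2\sigma}{1-2\sigma},\qquad2s\kappa<1.
\end{equation}
Let $t_k=2^{-k}$. Let $\eta$ be affine on each $[t_{k+1},t_k]$, with $\eta(t_k)=2^{k\kappa}$, and let $-\xi_k$ be its slope there. For $k\ge1$ put
\[
\lambda_k=\xi_k-\xi_{k-1}=c_\kappa2^{k(1+\kappa)},\qquad\eps_k=(k+2)^{-2},\qquad h_k=\eps_k^2/\lambda_k.
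\]
As $\kappa>1$, we have $c_\kappa\ge1$, and so $h_k\le t_k$. Let $g_k$ be a smooth $1$-periodic function with $|g_k|\le1$, $|g_k'|\le C/\eps_k$, and $g_k(y)=y$ for $|y|\le\frac12-\eps_k$. Define
\[
F(t,x)=\sum_{k\ge1}\one_{[t_k,t_k+h_k]}(t)\,\frac{g_k(\lambda_kx_1)}{h_k\,\eta(t)}\,e_1.
\]
By the first inequality in \eqref{eq:kappa},
\[
\int_0^1\|F(t)\|_{C^\sigma}^2dt\le C\sum_k\frac{(\lambda_k/\eps_k)^{2\sigma}}{h_k\,2^{2k\kappa}}\le C\sum_k\eps_k^{-3}\,2^{k[(1+\kappa)(1+2\sigma)-2\kappa]}<\infty.
\]

By Lemma \ref{lem:compact} there is a regular solution $Z$ with initial density $f_0=\one_{[0,1]^{2d}}$ and with densities $f(t)\le1$. We may take its filtration $(\mathcal F_t)$ to be right-continuous. Put $\Theta_k=\xi_kX_{t_k}+\eta(t_k)V_{t_k}$. On $[t_k,t_{k-1}]$ we have $d(\xi_{k-1}X+\eta V)=\eta\,dV$. Therefore
\begin{equation}\label{eq:phase}
\Theta_{k-1}-\Theta_k=\Big[\frac1{h_k}\int_{t_k}^{t_k+h_k}g_k(\lambda_kX_u)\,du-\lambda_kX_{t_k}\Big]+\int_{t_k}^{t_{k-1}}\eta\,dL.
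\end{equation}

If $s>0$, the last integral is a symmetric $2s$-stable variable with scale at most $2^{-k(\frac1{2s}-\kappa)}$. By \eqref{eq:kappa} its moment of order $s$ decays geometrically in $k$. So these integrals are almost surely absolutely summable. If $s=0$ they vanish.

Consider the event $\{\sup|Z|\le R\}$, and let $k$ be so large that $R\eps_k\le1$. Then $\lambda_kX_u$ moves by at most $\eps_k$ during $[t_k,t_k+h_k]$. So the bracket in \eqref{eq:phase} is within $\eps_k$ of an integer, unless $\lambda_kX_{t_k}$ is within $2\eps_k$ of $\frac12+\Z$. Since $f\le1$, this exception has probability at most $C_R\eps_k$ on our event, and $\sum_k\eps_k<\infty$. By the Borel--Cantelli lemma, the limit
\[
U=\lim_{k\to\infty}e^{2\pi i\Theta_k}
\]
exists almost surely. It is $\mathcal F_0$-measurable.

Since $f(t)\le1$ and $\Prob(Z_t\in[0,1]^{2d})\to1$, we have $f(t)\to f_0$ in $L^1$ as $t\to0$. For bounded continuous $\varphi$ and $j\in\Z\setminus\{0\}$, the Riemann--Lebesgue lemma gives
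\[
\E[\varphi(Z_0)U^j]=\lim_{k\to\infty}\int\varphi(x,v)\,e^{2\pi ij(\xi_kx_1+\eta(t_k)v_1)}f(t_k,x,v)\,dx\,dv=0.
\]
Thus $U$ is uniform on the circle and independent of $Z_0$.

Define probability measures by $d\Prob^\pm=(1\pm\Re U)\,d\Prob$. The weights are $\mathcal F_0$-measurable, so $Z$ is a solution of \eqref{eq:sde} under both measures. Under both, its initial law is $f_0$ and its densities are at most $2$. However,
\[
\E^\pm\cos(2\pi\Theta_k)\longrightarrow\pm\E(\Re U)^2=\pm\tfrac12.
\]
As $\Theta_k$ is a function of $Z_{t_k}$, the two bounded weak solutions differ at time $t_k$ for all large $k$.
\end{proof}

\subsection{Random pulses}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(2)]
\emph{Step 1: the force.} Fix $\beta\in(\sigma,\frac12)$ and put $\kappa=\frac12-\beta$. Fix a nonzero $\psi\in C_c^\infty(0,1)$ with $0\le\psi\le1$. For each large $k$ we place one pulse in the interval $I_k=[\frac1{k+1},\frac1k]$. Elsewhere $F=0$.

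Write $\lambda=2^k$ and $h=\lambda^{-\kappa}$. The pulse starts at a time $T_k$ that is uniform on the first half of $I_k$, and it lasts for a time $h$. Divide it into $\lceil k\lambda h\rceil$ equal cells, whose length $l$ lies between $1/(2k\lambda)$ and $1/(k\lambda)$. On the $j$-th cell let $g(t)$ be a standard complex Gaussian variable $g_{k,j}$ times the bump $\psi$ rescaled to that cell. During the pulse put
\[
F(t,x)=\lambda^{-\beta}\Re\big(g(t)e^{i\lambda x_1}\big)e_1.
\]
All the $T_k$ and $g_{k,j}$ are independent of each other and of $(Z_0,L)$. Here $Z_0$ has any bounded density.

Almost surely, $\max_j|g_{k,j}|\le k$ for all large $k$. The $k$-th pulse then has $C^\sigma_{t,x}$ norm at most $Ck^2\lambda^{\sigma-\beta}$. Hence $F\in C^\sigma([0,1]\times\R^d)$ almost surely, and $\Lambda=|V_0|+3\sup|L|+\|F\|_\infty$ is finite.

Let $F^n$ consist of the pulses with $k\le n$. Consider the two solutions with force $F^n$ and noise $L$ that start from $Z_0$ and from $Z_0+(2^{-n}e_1,0)$. Let $D(t)=|\bar X_t|+|\bar V_t|$ be their distance, so that $D(\frac1{n+1})=2^{-n}$. We claim that for large $k$, uniformly in $n\ge k$,
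\begin{equation}\label{eq:stage}
\Prob\Big(D(\tfrac1{k+1})\ge2^{-k-3},\ D(\tfrac1k)<2^{-k-2},\ \Lambda\le\sqrt k\Big)\le Ck^{-2}.
\end{equation}

\emph{Step 2: proof of \eqref{eq:stage}.} Write $T=T_k$ and $D_0=D(\frac1{k+1})$, and assume $D_0\ge1/(8\lambda)$. Outside the pulses the relative motion is rectilinear, and $D$ changes by a factor of at most $2$. So it is enough to show that $D(T+h)\ge1/(2\lambda)$.

Except with probability $Ck^{-2}$ over the choice of $T$,
\begin{equation}\label{eq:sep}
|\bar X_T|\ge k^{-4}D_0.
\end{equation}
Indeed, if $|\bar V_T|\le D_0/4$, then $|\bar X_T|\ge D_0/2$. Otherwise $\bar X_T$ is uniform on an interval of length at least $ck^{-2}D_0$.

Now condition on $Z_0$, $L$, $T$ and the pulses before $T$. Let $X^0$ and $X'^0$ be the continuations of the two solutions after time $T$ with the force switched off. They are determined by the conditioning. We may assume that \eqref{eq:sep} holds and that their speeds are at most $\sqrt k$, since otherwise $\Lambda>\sqrt k$. As $hk^4\to0$, their difference is $(1+o(1))\bar X_T$ throughout the pulse.

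Put
\[
M_t=\lambda^{-\beta}\int_T^tg(u)e^{i\lambda X_u^0}\,du,\qquad b=\lambda^{-1+\kappa/2},
\]
and define $M'$ in the same way from $X'^0$. Using Doob's inequality at the ends of the cells and the trivial bound inside them, we get $\E\sup|M|^2\le C\lambda^{-2\beta}hl\le Cb^2$. So $|M|,|M'|\le kb$ throughout the pulse, except with probability $Ck^{-2}$.

The deviation $p=X-X^0$ satisfies
\[
\dot p_t=\Re\int_T^te^{i\lambda p_u}dM_u=\Re\big(e^{i\lambda p_t}M_t\big)-\Re\int_T^ti\lambda e^{i\lambda p_u}M_u\,\dot p_u\,du.
\]
Since $\lambda h\cdot kb=k\lambda^{-\kappa/2}\to0$, the bound $|M|\le kb$ gives successively
\begin{equation}\label{eq:dev}
|\dot p|\le2kb,\qquad|p|\le2hkb=o(1/\lambda),\qquad|\dot p-\Re M|\le4\lambda h(kb)^2=4k^2/\lambda.
\end{equation}
The same bounds hold for the second solution.

If $|\bar X_T|\ge1/\lambda$, then \eqref{eq:dev} gives $|\bar X_{T+h}|\ge1/(2\lambda)$, as required. Otherwise $k^{-4}/8\le\lambda|\bar X_T|\le1$. On each cell $\lambda X^0$ varies by at most $k^{-1/2}$. So on each cell, $e^{i\lambda X^0}-e^{i\lambda X'^0}$ equals $1+o(1)$ times a constant of modulus at least $ck^{-4}$. Hence $\Re(M-M')_{T+h}$ is Gaussian with variance at least
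\[
c\lambda^{-2\beta}hl\,k^{-8}\ge ck^{-9}b^2.
\]
By \eqref{eq:dev}, the inequality $|\bar V_{T+h}|<1/\lambda$ forces this variable to lie in an interval of length $18k^2/\lambda$ that is determined by the conditioning. The probability of this is at most $Ck^7\lambda^{-\kappa/2}\le Ck^{-2}$. This proves \eqref{eq:stage}.

\emph{Step 3: passing to the limit.} Choose $k_0$ so large that $\Prob(\Lambda>\sqrt{k_0})+C\sum_{k\ge k_0}k^{-2}\le\frac12$. By \eqref{eq:stage},
\[
\Prob\big(D(1/k_0)\ge2^{-k_0-2}\big)\ge\tfrac12\qquad\text{for all }n\ge k_0.
\]
By the reverse Fatou lemma, there is a realisation $F\in C^\sigma$ for which the conditional probability of this event is at least $\frac14$ for infinitely many $n$. Fix this $F$, and apply Lemma \ref{lem:compact} to the two sequences along these $n$. The event is closed in the uniform topology. So the two limiting regular solutions, which have the same datum and the same noise, differ with probability at least $\frac14$.
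\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(3)]
We use $x_2$ as a clock. Extend the random force of part (2) by zero for $t\notin[0,1]$, and replace $t$ by $x_2$. The resulting time-independent field is almost surely in $C^\sigma(\R^d)$. Let $Z_0$ be uniform on a unit cube on which $-1\le x_2\le0$ and $2\le v_2\le3$.

The velocity $v_2$ is constant, and $x_2$ runs through $[0,1]$ before time $1$. As a function of $x_2$, the first coordinate solves the equation of part (2) with $L=0$ and with the force multiplied by $v_2^{-2}\in[\frac19,\frac14]$. This factor is a function of $Z_0$, and it changes only the constants in \eqref{eq:stage}. So the two approximate solutions are at uniform distance at least $c>0$ with probability at least $\frac12$. As in Step 3, we obtain a fixed field and two regular solutions $Z\ne Z'$ with $Z_0=Z_0'$.

There are then a time $t$ and disjoint balls $B,B'$ such that the event $\{Z_t\in B,\ Z_t'\in B'\}$ has positive probability. There is no noise, so $Z$ and $Z'$ remain regular solutions after conditioning on this event. Their marginals are bounded weak solutions that agree at time $0$ and differ at time $t$.
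\end{proof}

\begin{remark}
Let $s>0$ and $\max(\sigma_s,0)<\sigma<\frac12$, and take the force and the initial law of part (2). Then no regular solution is strong. Indeed, $L$ is a function of $Z$, so by Theorem \ref{thm:pde} the law of $(Z,L)$ is unique. If one regular solution were a function of $(Z_0,L)$, all of them would be the same function, contradicting part (2). For $s=1$, every solution with this initial law is regular, because Girsanov's theorem gives uniqueness in law. Thus the classical Langevin equation with a bounded H\"older continuous force may have no strong solution.
\end{remark}

\section{Possible extensions}\label{sec:ext}

\subsection{Endpoints and other classes of forces}
The cases $\sigma=\sigma_s$ and $\sigma=\frac12$ are not decided here, because Theorem \ref{thm:avg} loses the factor $(\lambda\tau)^\eps$. The force in Theorem \ref{thm:sharp}(1) is square integrable but unbounded in time. For $0<s<\frac12$ we do not know whether $\sigma_s$ remains the threshold for \eqref{eq:pde} among forces that are bounded in time or independent of it. For $s>\frac12$ the exponent $\sigma_s$ is negative, which suggests an extension to forces that are distributions.

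\subsection{Multi-component equations}
Duong and Lu also proposed chains $\dot x_1=x_2,\dots,\dot x_{n-1}=x_n$, with the noise acting on $x_n$. Suppose that a force $F(t,x_1)$ acts on the last component. The natural analogue of \eqref{eq:rect} is then that relative motions be close to polynomials of degree $n-1$. It would be interesting to find the corresponding thresholds.

\end{document}
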